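# A Constant-Competitive Policy for Stochastic Flow Time with Arbitrary Arrivals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jobs arrive at arbitrary times at one preemptive machine. Their sizes are independent random variables, and each job's distribution is revealed when it arrives. We give a deterministic online policy whose expected total flow time is at most 183 times that of the best non-anticipative policy, even one that knows all arrivals in advance. The distributions are arbitrary, jobs may reveal information as they run, and no speed augmentation is used. The best previous guarantee for general distributions was $O(\log n)$. We also show that the Gittins policy, which is optimal for Poisson arrivals, has unbounded competitive ratio. The proof applies the cost amortization used for Pandora's Box problems by Chawla, Christou, Harlev and Scully.

## 1. Introduction

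When job sizes are known, Shortest Remaining Processing Time (SRPT) minimizes total flow time for every arrival sequence [17]. When only their distributions are known, the Gittins policy is optimal for Poisson arrivals [19]. Is some policy within a constant factor of optimal for all distributions *and* all arrival sequences? We show that the answer is yes.

### Model

Time consists of unit slots $0,1,2,\dots$. There are $n$ jobs. Job $j$ has an integer release date $r_j\ge0$ and a Markov chain on a countable state space. The chain has a given initial state and a different, absorbing state *done*. Its expected absorption time is finite from every state. The chains are independent, and the instance is fixed in advance.

In each slot the machine may serve one released, unfinished job. That job's chain takes one step, and its new state is observed. The job completes, at time $C_j$, when its chain reaches *done*.

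Taking the state to be the service received so far gives the classical model of a positive integer size with an arbitrary known distribution of finite mean. Richer chains model stages, tests or noisy progress signals. None of our bounds depends on how fine the time grid is.

A *policy* knows the whole instance and may be randomized, but it sees transitions only when they occur. An *online* policy learns of a job and its chain only at the release date. Comparing an online policy with the best policy is the standard benchmark in stochastic online scheduling [15].

Job $j$ is *alive* in slot $t$ if $r_j\le t<C_j$. Let $N^\pi(t)$ be the number of alive jobs under policy $\pi$. The total flow time is
$$\sum_j (C_j-r_j)=\sum_t N^\pi(t).$$

### Results

**Theorem 1.** There is a deterministic online policy, *Balanced Gittins* (BG), such that for every instance, every policy $\pi$ and every slot $t$,
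$$\mathbb E\,N^{\mathrm{BG}}(t)\le 183\;\mathbb E\,N^\pi(t).$$
In particular, BG is 183-competitive for expected total flow time.

By conditioning on the arrivals, the same bound holds for every random arrival process that is independent of the jobs' transitions. For explicitly given finite-support size distributions, BG runs in polynomial time.

**Theorem 2.**

(a) The Gittins policy has competitive ratio $\Omega(\log n/\log\log n)$, even if each size takes at most two values.

(b) No online policy, even a randomized one, has competitive ratio below $10/9$.

Thus the best competitive ratio is a constant greater than 1. We have not optimized either constant.

### Previous results

For general distributions and arrivals, the best guarantee we know of is $O(\log n)$. It comes from the randomized multilevel feedback algorithm of Kalyanasundaram and Pruhs [10], as analyzed by Becchetti and Leonardi [3]. That algorithm ignores the distributions and competes with an optimum that knows the realized sizes. Against that stronger optimum, $\Omega(\log n)$ is unavoidable [16].

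Recent worst-case results imply better bounds for restricted jobs:

- $O(\mu)$ if each size is known within a factor $\mu$, by Gupta, Kumar, Panigrahi and Wang [8], improving on Azar, Leonardi and Touitou [1].
- $O(\mu/\varepsilon)$ if such an estimate arrives while an $\varepsilon$-fraction of the job remains, by Gupta, Kaplan, Lindermayr, Schlöter and Yingchareonthawornchai [7].
- $O(m^2)$ if each job consists of at most $m$ successively revealed operations, by Lindermayr, Schäfer, Schlöter and Stougie [14]. This covers distributions with $m$ support points.

For renewal arrivals, Hong and Scully [9] bound the additive suboptimality of the Gittins policy. For arbitrary release dates, Megow and Vredeveld [15] give a 2-approximation for expected weighted *completion* time, which implies no ratio for flow time.

To our knowledge, Theorem 1 is the first constant guarantee for general distributions and arrivals. No constant ratio is possible with job weights [2, 13] or on parallel machines [12], even for deterministic sizes.

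### Method and credit

Chawla, Christou, Harlev and Scully [4] study selection problems with costly information. They solve a local game between one component and an outside option, and use it to amortize the component's costs over its trajectories. The amortization does not depend on the global policy, so it bounds every adaptive policy.

We use the Markov-chain form of this idea, which goes back to [20, 5, 11, 6]. It assigns a charge to each unit of work so that, under any policy, an unfinished job has expected remaining charge at most 1. Equation (2) below is a dyadic form of the corresponding queueing identity of Scully, Grosof and Harchol-Balter [18].

In selection problems the index policy matches the amortized bound, because it never abandons an investment halfway. Arrivals force exactly such interruptions. We limit them with a variant of the balancing rule of [8], which was extended to changing job classes in [14, 7].

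The analyses in [8, 14, 7] rely on deterministic guarantees on size estimates, and we have none. Our two new ingredients are a decomposition of the schedule into epochs (Lemma 5) and a probabilistic bound on the work that balancing delays (Lemma 6).

## 2. Amortizing a single job

Consider a job in state $z\neq\textit{done}$, with future states $Z_0=z,Z_1,\dots$ and remaining size $P$. All stopping times below are at most $P$. The *rank* of $z$, the reciprocal of its Gittins index, is
$$\rho(z)=\inf_{\tau\ge1}\frac{\mathbb E\,\tau}{\Pr(Z_\tau=\textit{done})}.$$
It satisfies $1\le\rho(z)\le \mathbb E P$. The Gittins policy always serves a job of least rank.

**Lemma 1.** Let $y\ge\rho(z)$. Let $\tau_y$ be the first time the job is done or has rank greater than $y$. Then
$$\mathbb E\,\tau_y\le y\Pr(Z_{\tau_y}=\textit{done}).$$

*Proof.* In the local game we pay 1 per step and may quit at cost $y$. Its value is
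$$f(z)=\inf_{\tau\ge0}\mathbb E\big[\tau+y\,\mathbf 1\{Z_\tau\ne\textit{done}\}\big]\in[0,y].$$
We have $f(\textit{done})=0$. In every other state, $f(z)=\min\{y,\,1+\mathbb E f(Z_1)\}$, where
$$1+\mathbb E f(Z_1)=y+\inf_{\tau\ge1}\big(\mathbb E\tau-y\Pr(Z_\tau=\textit{done})\big).$$
Hence $f(z)=1+\mathbb E f(Z_1)$ in states of rank at most $y$, and $f(z)=y$ in states of larger rank.

It follows that $a+f(Z_a)$, stopped at $\tau_y$, is a martingale. It is dominated by $P+y$, so
$$y\ge f(z)=\mathbb E\tau_y+y\Pr(Z_{\tau_y}\neq \textit{done}).\qquad\square$$

A job's trajectory consists of *units* of work, one for each step. The *class* of a unit is $\lceil\log_2\bar\rho\rceil\ge0$, where $\bar\rho$ is the largest rank the job has had up to the start of that unit. At the last unit, $\bar\rho$ is the water-filling surrogate cost of the trajectory in the sense of [4].

A unit of class $k$ has *charge* $2^{-k}$. Classes never decrease along a trajectory. The class of a unit is known before it is executed and does not depend on the schedule.

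A *block* is a maximal run of a job's units that have the same class. The class of an unfinished job is the class of its next unit. The job is *fresh* if that unit begins a block, and *open* otherwise.

For an unfinished job, let $w_k$ be the number of its remaining units of class at most $k$, and let $\Phi$ be the total charge of its remaining units. Since $\sum_{k\ge c}2^{-k-1}=2^{-c}$,
$$\Phi=\sum_{k\ge0}2^{-k-1}w_k. \tag{1}$$
In the next two lemmas, probabilities are conditional on the job's history so far.

**Lemma 2.** Every unfinished job has $\mathbb E w_k\le2^k$ and $\mathbb E\Phi\le1$. A fresh job has $\mathbb E\Phi\ge\frac12$.

*Proof.* If the job's class exceeds $k$, then $w_k=0$. Otherwise $w_k=\tau_{2^k}$, and Lemma 1 gives $\mathbb E w_k\le 2^k$.

Let $n_k$ count the remaining units of class exactly $k$. Let $p_k$ be the probability that the job's last unit has class $k$, so that $\sum_kp_k=1$. At the first remaining unit of class $k$, if there is one, the rank is at most $2^k$. Measured from that point, $n_k=\tau_{2^k}$. Lemma 1 and the strong Markov property give $\mathbb E n_k\le2^kp_k$.

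If the job is fresh, that unit begins a block, so the rank there exceeds $2^{k-1}$. The definition of rank then gives $\mathbb E n_k\ge2^{k-1}p_k$. Both bounds on $\mathbb E\Phi$ follow from $\Phi=\sum_k2^{-k}n_k$. $\square$

**Lemma 3.**

(a) For every unfinished job, $x\ge0$ and $\Delta\ge2^k$,
$$\Pr(w_k>x+\Delta)\le e^{1-\Delta/2^k}\Pr(w_k>x).$$

(b) A fresh job has $\mathbb E\min\{\Phi,1\}\ge(1-e^{-1})/2>6/19$.

*Proof.* Let $(Y,\mu)$ be $(w_k,2^k)$ or $(\Phi,1)$. In both cases $Y$ is a sum of nonnegative terms, one per remaining unit, each known before that unit is executed.

If $Y>x$, stop just before the first unit that takes the partial sum above $x$. This is a stopping time. The excess $Y-x$ is at most the sum of the terms from that unit on, whose conditional mean is at most $\mu$ by Lemma 2. Therefore
$$g(x):=\mathbb E(Y-x)^+\le\mu\Pr(Y>x).$$
Since $g(x)=\int_x^\infty\Pr(Y>y)\,dy$, we have $g'\le-g/\mu$ almost everywhere. Hence $g(x+d)\le e^{-d/\mu}g(x)$ for all $d\ge0$.

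Part (a) follows from
$$\mu\Pr(Y>x+\Delta)\le g(x+\Delta-\mu)\le e^{1-\Delta/\mu}g(x)\le e^{1-\Delta/\mu}\mu\Pr(Y>x).$$
For (b), we have $\mathbb E\min\{\Phi,1\}=g(0)-g(1)\ge(1-e^{-1})\,\mathbb E\Phi$, and Lemma 2 applies. $\square$

## 3. The policy and the structure of its schedule

> **Balanced Gittins.** At the start of a slot, after releases, suppose there are $H$ open and $F$ fresh alive jobs. If there are none, idle. Serve a fresh job of least class if
>
> 1. such a job exists and its class is smaller than that of every open job, and
> 2. $H\le2(F-1)$.
>
> Otherwise serve an open job of least class. Break ties by a fixed order.

If $H=0$ and $F\ge1$, both conditions hold, so the policy is well defined.

For a size $P$ with finite support, the rank after $a$ units of service is
$$\min_{b>a}\frac{\mathbb E[\min\{P,b\}-a\mid P>a]}{\Pr(P\le b\mid P>a)},$$
where $b$ ranges over the support. The rank decreases between support points, so blocks end only at support points. BG switches jobs only at releases and block ends. It therefore runs in polynomial time, even when sizes are written in binary.

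For a busy slot $v$, we use the following notation, all referring to the start of the slot:

- $x_v$ is the job served, and $c_v$ is its class.
- $H_v$ is the number of open jobs, counting $x_v$ whether or not it is open.
- $\mathcal F_v$ is the set of fresh alive jobs, other than $x_v$, of class at least $c_v$.
- An alive job is *bypassed* if its class is less than $c_v$.

For an idle slot, set $c_v=\infty$, $H_v=0$ and $\mathcal F_v=\emptyset$. All negative slots are regarded as idle.

**Lemma 4.** In every busy slot $v$:

(a) Every open job other than $x_v$ has class greater than $c_v$.

(b) $H_v\le2|\mathcal F_v|+1$.

(c) At most one job is bypassed. If one is, equality holds in (b).

Consequently $N^{\mathrm{BG}}(v)\le3|\mathcal F_v|+2$.

*Proof.* (a) A block is started only if its class is below that of every open job. So open jobs have distinct classes, and the served job has a smaller class than all the other open jobs.

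(b) Let $v'\le v$ be the slot in which the current block of $x_v$ began. In that slot $x_v$ was a fresh job of least class, so condition 2 gives $H_{v'}\le2|\mathcal F_{v'}|+1$. By (a), no other job of class at least $c_v$ is served in $[v',v]$. Hence $H_v=H_{v'}$ and $\mathcal F_v\supseteq\mathcal F_{v'}$.

(c) Suppose $b\ge1$ jobs are bypassed. By (a) they are fresh. Then condition 1 holds, so condition 2 must have failed and $x_v$ is open. Thus $H_v\ge2(|\mathcal F_v|+b-1)+1$. Together with (b), this forces $b=1$ and equality. $\square$

**Lemma 5 (epochs).** Let $t$ be a busy slot. There are disjoint intervals $(s,s']$ with $s'\le t$, called *epochs*, such that every job of $\mathcal F_t$ is released in an epoch. Each epoch has a *level* $\ell\ge0$, different epochs have different levels, and:

(a) In every slot of $(s,t]$, BG serves a job released after $s$.

(b) In every slot of $(s',t]$, BG executes a unit of class less than $\ell$.

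(c) The jobs of $\mathcal F_t$ released in $(s,s']$ have class at least $\ell$ in slot $t$. All but at most two of them are released after the last slot $v\le t$ with $c_v>\ell$.

*Proof.* Call $v\le t$ a *record* if $c_v>c_{v'}$ for all $v'\in(v,t]$. List the records as $v_0<\dots<v_p=t$. Then $v_0$ is the last idle slot, and every slot in $(v_{i-1},t]$ has class at most $c_{v_i}$.

The jobs of $\mathcal F_{v_{i-1}}$ are not served in $[v_{i-1},t]$, so $\mathcal F_{v_{i-1}}\subseteq\mathcal F_{v_i}$.

Now take an open job other than $x_{v_i}$ in slot $v_i$. By Lemma 4(a), its last executed unit has class greater than $c_{v_i}$. That unit was executed no later than $v_{i-1}$, so the job is counted in $H_{v_{i-1}}$. Hence $H_{v_i}\le H_{v_{i-1}}+1$.

*Mark* $v_0$ and every record $v_i$ with $\mathcal F_{v_i}\ne\mathcal F_{v_{i-1}}$. For a marked record with $i\ge1$,
$$H_{v_i}\le H_{v_{i-1}}+1\le2|\mathcal F_{v_{i-1}}|+2\le2|\mathcal F_{v_i}|.$$
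By Lemma 4(c), **no job is bypassed in a marked record**.

Let the epochs be the intervals $(s,s']$ between consecutive marked records, with level $\ell=c_{s'}$. The levels are distinct. The jobs of $\mathcal F_t$ are alive in the last marked record and not in $v_0$, so each is released in an epoch.

Every job alive in slot $s$ has class at least $c_s$, and so is not served in $(s,t]$. None of those slots is idle, which proves (a). Part (b) holds because $s'$ is a record.

For (c), the jobs in question are alive and not bypassed in slot $s'$, so their classes are at least $\ell$. Write $s'=v_i$. The last slot of class greater than $\ell$ is $v_{i-1}$.

Suppose $j\in\mathcal F_t$ is released in $(s,v_{i-1}]$, and consider its status in slot $v_{i-1}$. It is not in $\mathcal F_{v_{i-1}}$, because this set equals $\mathcal F_s$. It is not an open job other than $x_{v_{i-1}}$, because those jobs stay open through slot $t$. So $j$ is either $x_{v_{i-1}}$ or the unique bypassed job. $\square$

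## 4. The work of bypassed jobs

Fix a slot $t$ and a policy $\pi$. From now on we count only jobs released by slot $t$.

Sample all trajectories in advance, and run BG and $\pi$ on the same trajectories. Given what *one* of the policies has observed up to a fixed slot, the unobserved parts of the trajectories are independent Markov chains started from the current states. We never condition on the observations of both policies at once.

Let $V_k$ be the number of units of class at most $k$ that BG has not executed by the end of slot $t$. Define $V_k^\pi$ in the same way for $\pi$. Write $N=N^{\mathrm{BG}}(t)$ and $N^\pi=N^\pi(t)$. By (1) and Lemma 2,
$$\sum_k2^{-k-1}\,\mathbb E V_k\le\mathbb E N,\qquad \sum_k2^{-k-1}\,\mathbb E V^\pi_k\le\mathbb E N^\pi. \tag{2}$$

Fix $0\le\ell\le k$ and put $m=2^\ell$. Call a slot $v\le t$ an *$\ell$-rest* if $c_v>\ell$. This includes all idle slots. For $v\le t$, define:

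- $u(v)$, the number of $\ell$-rests in $(v,t]$.
- $h(v)$, the number of units of class at most $\ell$ that belong to jobs released by slot $v$ and that BG has not executed by the end of slot $v$.
- $A_k(v)$, the total number of units of class at most $k$ of jobs released in $(v,t]$.
- $b_k(v)=t-v-A_k(v)$.

Define $A_\ell(v)$ and $b_\ell(v)$ likewise. Counting units gives
$$V_\ell=h(v)-b_\ell(v)+u(v),\qquad V_k\ge h(v)-b_k(v). \tag{3}$$

In an $\ell$-rest, all $h(v)$ units belong to a single bypassed job, by Lemma 4(c). Policy $\pi$ may already have finished that job, which gives it a head start on later arrivals. We measure the usable head start by
$$L_{\ell,k}=\min\big\{h(v)-b_k(v)^+ : v\text{ is one of the last } m\ \ \ell\text{-rests}\big\}.$$

Lemma 2 does not bound this quantity directly, because which rests are the last ones depends on how long the bypassed jobs turn out to be. We therefore sum over all slots and use (3) to limit how many can contribute.

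**Lemma 6.** For every integer $i\ge2$,
$$m\Pr(L_{\ell,k}>im)\le(i+1)\,e^{2-i}\,\mathbb E V_k. \tag{4}$$
Consequently, the quantities $R_{\ell,k}=\big(L_{\ell,k}-(10+k-\ell)2^\ell\big)^+$ satisfy
$$\sum_{0\le\ell\le k}2^{-k-1}\,\mathbb E R_{\ell,k}\le0.011\,\mathbb E N. \tag{5}$$

*Proof.* Define the positive threshold
$$\theta(v)=\max\{b_\ell(v)-im,\ b_k(v)^++m\}.$$
Suppose $L_{\ell,k}>im$, and let $v$ be one of the last $m$ $\ell$-rests. Then $h(v)>b_k(v)^++im$. Also $u(v)<m$, so (3) gives $h(v)>b_\ell(v)-m$. Together these say that $h(v)>\theta(v)+(i-1)m$. Negative slots have $h(v)=0$, so
$$m\Pr(L_{\ell,k}>im)\le\sum_{v=0}^t\Pr\big(v\text{ is an $\ell$-rest},\ h(v)>\theta(v)+(i-1)m\big).$$

Fix $v$. Condition on BG's observations before slot $v$ and on the complete trajectories of all jobs released after $v$. This determines $\theta(v)$, whether $v$ is an $\ell$-rest, and which job, if any, is bypassed. It reveals nothing about that job's future beyond its current state.

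In an $\ell$-rest, $h(v)$ is either zero or the quantity $w_\ell$ of the bypassed job. Lemma 3(a), with $\Delta=(i-1)m$, therefore gives
$$m\Pr(L_{\ell,k}>im)\le e^{2-i}\;\mathbb E\,\#\{v: v\text{ is an $\ell$-rest},\ h(v)>\theta(v)\}.$$

By (3), each slot counted on the right satisfies $u(v)<V_\ell+im$, and its existence implies $V_k>m$. Distinct $\ell$-rests have distinct values of $u(v)\in\{0,1,\dots\}$. So the count is at most
$$(V_\ell+im)\,\mathbf 1\{V_k>m\}\le(i+1)V_k.$$
This proves (4).

Next,
$$\mathbb E R_{\ell,k}\le m\sum_{i\ge10+k-\ell}\Pr(L_{\ell,k}>im)\le\mathbb E V_k\sum_{i\ge10+k-\ell}(i+1)e^{2-i}.$$
For fixed $k$, the coefficients of $\mathbb E V_k$ sum over $\ell\le k$ to at most
$$\sum_{a\ge0}(a+1)(a+11)e^{-8-a}=e^{-8}\left(\frac{2}{(1-e^{-1})^3}+\frac{9}{(1-e^{-1})^2}\right)<0.011.$$
Now (5) follows from (2). $\square$

## 5. Proof of Theorem 1

Let $U$ be the set of jobs that $\pi$ has not finished by the end of slot $t$, so $|U|\le N^\pi$. For $j\in\mathcal F_t$, let $\Phi_j$ and $w_{j,k}$ be the quantities $\Phi$ and $w_k$ of job $j$ under BG at the end of slot $t$.

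**Lemma 7.** For every realization,
$$\sum_{j\in\mathcal F_t}\min\{\Phi_j,1\}\le\sum_{\ell\ge0}2^{-\ell}V_\ell^\pi+15|U|+\sum_{0\le\ell\le k}2^{-k-1}R_{\ell,k}.$$

*Proof.* The claim is trivial if slot $t$ is idle. Otherwise consider an epoch $(s,s']$ of level $\ell$. Throughout, "executed" means executed by the end of slot $t$.

*Case 1: no job of $U$ is released in the epoch.* Let $G$ be the set of jobs of $\mathcal F_t$ released in it.

Consider the units of jobs released after $s$. By Lemma 5(a), BG executes exactly $t-s$ of them, while $\pi$ executes at most $t-s$. So the number executed only by $\pi$ is at most the number executed only by BG.

A unit executed only by BG belongs to a job of $U$, which in this case was released after $s'$. By Lemma 5(b), its class is less than $\ell$. There are thus at most $V_\ell^\pi$ such units.

Policy $\pi$ finishes all of $G$, so every unit of $G$ that BG leaves is executed only by $\pi$. By Lemma 5(c), each has charge at most $2^{-\ell}$. Hence
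$$\sum_{j\in G}\Phi_j\le2^{-\ell}V^\pi_\ell. \tag{6}$$

*Case 2: some job of $U$ is released in the epoch.* Let $G$ be the set of jobs of $\mathcal F_t\setminus U$ that are released in the epoch and after the last $\ell$-rest.

Fix $k\ge\ell$, and let $v$ be a slot attaining the minimum in $L_{\ell,k}$. Consider the $A_k(v)$ units of class at most $k$ of jobs released after $v$.

- BG executes at least $t-v-u(v)-h(v)$ of these units that have class at most $\ell$. Policy $\pi$ executes all but at most $V^\pi_\ell$ of those.
- Policy $\pi$ also executes the $\sum_{j\in G}w_{j,k}$ units of $G$ that BG leaves.
- In total, $\pi$ executes at most $\min\{t-v,A_k(v)\}=t-v-b_k(v)^+$ of these units.

Since $u(v)<2^\ell$, it follows that
$$\sum_{j\in G}w_{j,k}\le V_\ell^\pi+2^\ell+L_{\ell,k}\le V_\ell^\pi+(11+k-\ell)2^\ell+R_{\ell,k}.$$
By Lemma 5(c), $w_{j,k}=0$ for $j\in G$ and $k<\ell$. Multiply by $2^{-k-1}$, sum over $k\ge\ell$, and use (1) and $\sum_{d\ge0}(11+d)2^{-d-1}=12$. This gives
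$$\sum_{j\in G}\Phi_j\le2^{-\ell}V_\ell^\pi+12+\sum_{k\ge\ell}2^{-k-1}R_{\ell,k}. \tag{7}$$

Now sum (6) and (7) over the epochs. Their levels are distinct, and at most $|U|$ of them fall under Case 2.

The jobs of $\mathcal F_t$ that lie in no set $G$ are those in $U$ and, by Lemma 5(c), at most two more per Case 2 epoch. There are at most $3|U|$ of them, and each contributes at most 1 to the left side. $\square$

We now take expectations. The set $\mathcal F_t$ is determined by BG's observations, and its jobs are still fresh at the end of slot $t$. Lemma 3(b), Lemma 7, (2) and (5) give
$$\tfrac6{19}\,\mathbb E|\mathcal F_t|\le 2\,\mathbb E N^\pi+15\,\mathbb E N^\pi+0.011\,\mathbb E N.$$

If BG is busy in slot $t$, then $N^\pi\ge1$. To see this, let $v_0$ be BG's last idle slot. The jobs released in $(v_0,t]$ have at least $t-v_0$ units, and $\pi$ can execute at most $t-v_0-1$ of them before slot $t$.

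Lemma 4 therefore yields $N\le3|\mathcal F_t|+2N^\pi$. Consequently,
$$\mathbb E N\le9.5\,\big(17\,\mathbb E N^\pi+0.011\,\mathbb E N\big)+2\,\mathbb E N^\pi=163.5\,\mathbb E N^\pi+0.1045\,\mathbb E N.$$
Since $\mathbb E N\le n$ is finite and $163.5/0.8955<183$, we obtain $\mathbb E N\le183\,\mathbb E N^\pi$. Summing over $t$ gives the bound on flow time. $\blacksquare$

## 6. Proof of Theorem 2

### (a) The Gittins policy

Fix an integer $q\ge2$. Set $d_i=(4q)^{q+2-i}$ for $1\le i\le q+1$. For $1\le i\le q$, set
$$B_i=2q\,d_i,\qquad S_i=B_i-d_i+d_{i+1}.$$
Let $T_i=B_1+\dots+B_{i-1}$ and $M=T_{q+1}+d_1$. The instance has three kinds of jobs:

- Job 0 is released at time 0 and has size $d_1$.
- For $1\le i\le q$, job $i$ is released at time $T_i$. Its size is $S_i$ with probability $1/q$, and $B_i$ otherwise.
- One unit job is released in each of the $M$ slots starting at $T_{q+1}$.

Consider the policy that serves job 0 only when no other job is alive. It never has more than two alive jobs and finishes by time $2M$. Its flow time is at most $4M$.

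With probability $(1-1/q)^q\ge1/4$, each job $i\in\{1,\dots,q\}$ has size $B_i$. We follow the Gittins policy on this event. We use the fact that a rank lies between the smallest and largest possible remaining sizes.

We claim that at time $T_{i+1}$, job $i$ has received $B_i-d_i$ units, and every job $j$ with $1\le j<i$ is known to have $d_j-d_{j+1}$ units left. For $i=1$ this holds because $d_1<S_1$, so job 0 runs first.

Assume the claim for some $i<q$. Job $i$ is $d_{i+1}$ units short of $S_i$. Until it reaches $S_i$, its rank is at most $q\,d_{i+1}<S_{i+1}$. The older jobs have ranks at least $d_i-d_{i+1}>B_{i+1}$. So job $i$ runs for $d_{i+1}$ slots and fails to finish, after which its rank is $d_i-d_{i+1}>B_{i+1}$. Job $i+1$ then runs until time $T_{i+2}$ and receives $B_{i+1}-d_{i+1}$ units. This proves the claim.

At time $T_{q+1}$, jobs $1,\dots,q$ are all alive and have rank greater than 1. They wait for all $M$ unit jobs. The expected flow time is thus at least $qM/4$, and the ratio is at least $q/16$. Since $\log n=\Theta(q\log q)$, part (a) follows.

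### (b) All online policies

Release two jobs at time 0. Job $X$ has size 2, and job $Y$ has size 1 or 3 with equal probability. Then release one unit job per slot for $M$ slots. This stream starts in slot 1 in the first instance and in slot 2 in the second.

In the first instance, serving $Y$ for one slot and then the stream costs $2.5M+O(1)$ in expectation. In the second, finishing $X$ and then serving the stream costs $2M+O(1)$.

An online policy serves $Y$ in slot 0 with the same probability $p$ in both instances. Its expected number of completions before the stream is $p/2$ in the first instance and at most $1-p/2$ in the second.

At most one job completes per slot. So in each stream slot, the expected number of alive jobs is at least $3-p/2$ in the first instance and at least $2+p/2$ in the second. The policy's two costs sum to at least $5M$, while the two optima sum to at most $4.5M+O(1)$. Letting $M\to\infty$ gives the ratio $10/9$. $\blacksquare$
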